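\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bdelta}{\bm\delta}
\newcommand{\mass}{\operatorname{mass}}

\title{Percolation on a product of trees at the uniqueness threshold}
\author{Claude}
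\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bernoulli bond percolation on a product of $N\geq2$ regular trees of degrees at least three. We prove that the uniqueness threshold $p_u$ equals the $L^2$ boundedness threshold $p_{2\to2}$, so that the triangle diagram is finite for every $p<p_u$. When the degrees are equal we determine the two-point function at $p_u$ up to constants, and deduce that the triangle condition holds at $p_u$ if and only if $N\geq3$. This answers all parts of a question of Hutchcroft (2017). The proofs use no small parameter.
\end{abstract}

\section{Introduction}

In \cite{H}, Hutchcroft showed that percolation on a product of regular trees has $p_c<p_u$ and satisfies the triangle condition at $p_c$, extending a theorem of Kozma \cite{Kozma}. Both conclusions are now known much more generally: for graphs with a nonunimodular quasi-transitive group of automorphisms \cite{Hnonuni}, and, by a recent preprint of OpenAI \cite{OpenAI}, for all nonamenable quasi-transitive graphs. The latter work proves that $p_c<p_{2\to2}\leq p_u$. Here $p_{2\to2}$, introduced in \cite{Hhyp}, is the supremum of those $p$ for which the matrix of connection probabilities $\tau_p(x,y)$ is bounded on $\ell^2$.

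These results give an interval above $p_c$ on which connection probabilities decay quickly, but they do not say whether it reaches $p_u$. For a power of a tree, \cite[Question 1.9]{H} asks whether the triangle condition holds at $p_u$, whether $\tau_{p_u}$ decays at half the exponential rate of volume growth, and whether it has a further polynomial decay. In this note we answer all three questions.

Throughout, $G=T_1\times\cdots\times T_N$ is a Cartesian product of $N\geq2$ regular trees of degrees $k_i\geq3$, with root $0$, and $q_i=k_i-1$. We write $\bd(x,y)\in\N^N$ for the vector of coordinatewise distances, where $\N=\{0,1,\ldots\}$, and put $\bdelta=(\log q_i)_{i=1}^N$ and $|\bn|=\sum_in_i$. The triangle diagram is $\nabla_p=\sum_{x,y}\tau_p(0,x)\tau_p(x,y)\tau_p(y,0)$.

\begin{thm}[The uniqueness threshold]\label{thm:pu}
For every $N\geq2$ and all degrees $k_1,\ldots,k_N\geq3$, we have $p_u=p_{2\to2}$, and $\nabla_p<\infty$ for every $p<p_u$. Moreover, the inequality
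\[
\tau_p(x,y)\leq\exp\Bigl[-\frac12\,\bdelta\cdot\bd(x,y)\Bigr]
\]
holds for all $x$ and $y$ if and only if $p\leq p_u$.
\end{thm}

\begin{thm}[Triangle condition at $p_u$]\label{thm:triangle}
Let $T$ be a regular tree of degree $k\geq3$ and let $G=T^N$ with $N\geq2$. Then $\sum_x\tau_{p_u}(0,x)^2<\infty$, while $\nabla_{p_u}<\infty$ if and only if $N\geq3$.
\end{thm}

Theorem~\ref{thm:triangle} is a consequence of the next estimate, which is our main result. The symbol $\asymp$ means that the ratio of the two sides lies between positive constants depending only on $G$.

\begin{thm}[Two-point function at $p_u$]\label{thm:twopoint}
Let $T$ be a regular tree of degree $k\geq3$ and let $G=T^N$ with $N\geq2$. For all vertices $x,y$, writing $\bn=\bd(x,y)$,
\begin{equation}\label{eq:main}
\tau_{p_u}(x,y)\asymp\frac{\prod_{i=1}^N(1+n_i)}{(1+|\bn|)^{3N-2}}\,(k-1)^{-|\bn|/2}.
\end{equation}
\end{thm}

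In particular, the polynomial factor $|\bn|^{-\gamma_N}$ sought in \cite[Question 1.9]{H} can be taken with $\gamma_N=2N-2$, and no larger exponent is possible. We also obtain a mean-field exponent at $p_u$ for the critically tilted susceptibility $\chi_{p,1/2}$ of \cite{H,Hnonuni}, whose definition is recalled in Section~\ref{sec:threshold}.

\begin{corollary}[Mean-field exponent at $p_u$]\label{cor:exponent}
In the setting of Theorem~\ref{thm:twopoint}, $\chi_{p,1/2}\asymp(p_u-p)^{-1}$ as $p\nearrow p_u$.
\end{corollary}

\begin{remark}
The closest earlier results concern products with an amenable factor. Schonmann \cite{Schonmann} proved that connection probabilities along the tree in $T\times\Z$ are at most $(k-1)^{-n/2}$ at $p_u$. Yamamoto \cite{Yamamoto} showed that the triangle diagram of that graph is finite below $p_u$ and infinite at $p_u$. Hutchcroft and Pan \cite{HP} proved that $p_u=p_{2\to2}$ for the product of $T$ with any infinite amenable Cayley graph, and for the lamplighter graph over $T$. Their proof uses amenability of the fibres, which fails here. Non-uniqueness at $p_u$ on nonamenable products is due to Peres \cite{Peres}. We know of no earlier nonamenable transitive graph for which the triangle condition was proved at $p_u$.
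\end{remark}

\begin{remark}
The right-hand side of \eqref{eq:main} has the form of a random walk Green function at the bottom of the spectrum; see \cite{PW,Trojan} for such estimates on products of trees and on buildings. It thus supports the analogy, discussed in \cite{HP}, between $p_u$ and the recurrence threshold of branching random walk. The main step of the proof, Proposition~\ref{prop:ancona}, is a percolation counterpart of the Ancona inequalities at the spectral radius of Gou\"ezel and Lalley \cite{GL}, although it is proved differently.
\end{remark}

For arbitrary degrees, we show that the exponential rate in Theorem~\ref{thm:pu} is attained at $p_u$ along at least one coordinate axis. The proof of Theorem~\ref{thm:twopoint} needs this along every axis, which follows by symmetry when the degrees are equal. We leave the general case open.

\begin{question}
Does \eqref{eq:main} hold for unequal degrees, with $\exp[-\frac12\bdelta\cdot\bn]$ in place of $(k-1)^{-|\bn|/2}$?
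\end{question}

\section{Proof of Theorem~\ref{thm:pu}}\label{sec:threshold}

Besides the Harris--FKG and BK inequalities, the main input is an inequality of Gladkov \cite[Theorem 1.1]{Gladkov}: for Bernoulli bond percolation on any connected, locally finite, simple graph,
\begin{equation}\label{eq:gladkov}
\P(x\leftrightarrow y\leftrightarrow z)^2\leq8\,\P(x\leftrightarrow y)\,\P(y\leftrightarrow z)\,\P(z\leftrightarrow x).
\end{equation}
(This is trivial if two of the points coincide.) We also use that $\tau_{p^\theta}\geq\tau_p^\theta$ for $0<\theta\leq1$ \cite[Theorem 2.38]{Grimmett}, and that on a Cayley graph, such as $G$, there is a unique infinite cluster whenever $\inf_{x,y}\tau_p(x,y)>0$ \cite[Theorem 4.1]{LS}. Constants $c,C\in(0,\infty)$ depend only on $G$ unless stated otherwise.

For a connected subgraph $S$ of $G$, let $\tau_p^S(x,y)$ be the probability of a connection inside $S$, and let $\tau^S_{p,\ell}(x,y)$ be the probability of such a connection by a path of length at most $\ell$. We omit $S$ when $S=G$. Since $\tau^S_p=\sup_\ell\tau^S_{p,\ell}$, the function $\tau_p^S$ is increasing and left-continuous in $p$.

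The following notation applies to any finite product of regular trees. Fix an end of each tree. As in \cite{H}, put $\Delta(x,y)=\prod_iq_i^{h_i(x_i,y_i)}$, where $h_i(x_i,y_i)$ is the number of steps towards the end minus the number of steps away from it on the geodesic from $x_i$ to $y_i$. A non-negative matrix $A(x,y)$ is \textbf{radial} if it is a function $A(\bn)$ of $\bn=\bd(x,y)$. For such a matrix define
\[
\widetilde A(\bn)=e^{\bdelta\cdot\bn/2}A(\bn)\qquad\text{and}\qquad[A]=\sum_yA(x,y)\Delta(x,y)^{1/2},
\]
the sum being independent of $x$. Since $\Delta(x,z)=\Delta(x,y)\Delta(y,z)$, we have $[AB]=[A][B]$, and the Schur test with the function $\Delta(0,\cdot)^{1/2}$ gives $\|A\|_{2\to2}\leq[A]$.

Call a triple $(\ba,\bb,\bn)$ \textbf{admissible} if $|a_i-b_i|\leq n_i\leq a_i+b_i$ and $a_i+b_i+n_i$ is even for every $i$. Put
\[
D(\bn)=\prod_i(1+n_i),\qquad(F\circledast F')(\bn)=\sum_{\ba,\bb\,:\,(\ba,\bb,\bn)\text{ admissible}}F(\ba)F'(\bb).
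\]
Then
\begin{equation}\label{eq:radial}
[A]\asymp\sum_{\bn}\widetilde A(\bn)D(\bn)\qquad\text{and}\qquad\widetilde{AB}\asymp\widetilde A\circledast\widetilde B.
\end{equation}
Both facts come from counting in one tree of degree $q+1$. For $0\leq b\leq n$, between $q^b/2$ and $q^b$ geodesics of length $n$ from a given vertex take exactly $b$ steps away from the end, and for each of them $\Delta=q^{n-2b}$. Given two vertices at distance $n$, the number of vertices at distances $a$ and $b$ from them is between $\frac12q^{(a+b-n)/2}$ and $\frac32q^{(a+b-n)/2}$ if $(a,b,n)$ is admissible, and is zero otherwise.

The matrix $\tau_p$ is radial. We write
\[
f_p=\widetilde\tau_p,\qquad\chi_{p,1/2}=[\tau_p],\qquad p_t=\sup\{p:\chi_{p,1/2}<\infty\}.
\]
By \cite[Lemmas 2.1 and 2.2]{H}, we have $\nabla_p\leq\chi_{p,1/2}^3$, and the set of $p$ with $\chi_{p,1/2}<\infty$ is open. Thus $p_t>0$ and
\begin{equation}\label{eq:diverges}
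\chi_{p_t,1/2}=\infty.
\end{equation}
Also $p_t\leq p_{2\to2}\leq p_u$, the second inequality because uniqueness implies $\inf\tau_p>0$. Harris--FKG gives $f_p(\ba+\bb)\geq f_p(\ba)f_p(\bb)$. For $p<p_t$ the function $f_p$ is bounded by \eqref{eq:radial}, and is therefore at most $1$. By left-continuity,
\begin{equation}\label{eq:apriori}
f_p\leq1\qquad\text{for every }p\leq p_t.
\end{equation}
In particular $p_t<1$. Our task is to show that $p_t=p_u$.

We begin by converting intersections of independent clusters into connections. Let $\omega$ and $\omega'$ be independent Bernoulli-$p$ percolations on $S$, where $p>0$. Let $K$ be the cluster of $x$ in $\omega$, let $K'$ be the cluster of $y$ in $\omega'$, and let $K'_\ell$ be the set of vertices joined to $y$ by an $\omega'$-open path of length at most $\ell$. The coupling in the next proof is standard; compare \cite{AN,Htriangle}.

\begin{lemma}\label{lem:glue}
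For $\ell\geq1$ and $0<\eps\leq1-p$,
\[
\P(K\cap K'_\ell\neq\emptyset)\leq\frac{2\ell}p\,\tau^S_p(x,y)\qquad\text{and}\qquad\P(K\cap K'\neq\emptyset)\leq\frac1\eps\,\tau^S_{p+\eps}(x,y).
\]
\end{lemma}

\begin{proof}
Let $\omega''$ agree with $\omega$ on edges touching $K$ and with $\omega'$ elsewhere. Exploring $K$ one edge at a time shows that $\omega''$ is Bernoulli-$p$ percolation, and the cluster of $x$ in $\omega''$ is $K$. Suppose that $y\notin K$ and that an $\omega'$-open path from $y$ reaches $K$. The edge $e$ by which it first enters $K$ is closed and pivotal for $\{x\leftrightarrow y\}$ in $\omega''$, and the earlier edges of the path are open in $\omega''$. Opening each closed edge independently with probability $\eps/(1-p)$ now proves the second inequality.

For the first, let $E_e$ be the event that $e$ is pivotal for $\{x\leftrightarrow y\}$ and that an open path of length less than $\ell$, avoiding $e$, joins $y$ to an endpoint of $e$. This event is independent of the state of $e$. Every self-avoiding open path from $y$ to $x$ crosses the open pivotal edges in the same order, and $E_e$ can hold only for the first $\ell$ of them. Hence
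\[
\P(K\cap K'_\ell\neq\emptyset)\leq\tau_p^S(x,y)+\frac1p\sum_e\P(E_e,\ e\text{ open})\leq\Bigl(1+\frac\ell p\Bigr)\tau_p^S(x,y).\qedhere
\]
\end{proof}

For a set $\Lambda$ of vertices of $S$, let $\|\tau_p^S\|_\Lambda$ be the norm of the restriction of $\tau^S_p$ to $\ell^2(\Lambda)$.

\begin{lemma}\label{lem:second}
Suppose that $\|\tau_p^S\|_\Lambda$ and $I=\sum_{z\in\Lambda}\tau_p^S(x,z)\tau_p^S(z,y)$ are finite, with $\Lambda$ non-empty. Then
\begin{equation}\label{eq:hit}
\P(K\cap K'\cap\Lambda\neq\emptyset)\geq\frac{I}{8\|\tau_p^S\|_\Lambda}
\end{equation}
and, for every $\ell\geq1$,
\begin{equation}\label{eq:back}
\tau_p^S(x,y)\geq\frac{p}{16\,\ell\,I\,\|\tau_p^S\|_\Lambda}\Bigl(\sum_{z\in\Lambda}\tau^S_p(x,z)\tau^S_{p,\ell}(z,y)\Bigr)^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $w(z)=\tau^S_p(x,z)\tau^S_p(z,y)$. Applying \eqref{eq:gladkov} to each of the two clusters gives
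\[
\E|K\cap K'\cap\Lambda|^2\leq8\sum_{z,z'\in\Lambda}\sqrt{w(z)}\,\tau_p^S(z,z')\sqrt{w(z')}\leq8\|\tau_p^S\|_\Lambda I.
\]
Now use $\P(Z>0)\geq(\E Z)^2/\E Z^2$. The choice $Z=|K\cap K'\cap\Lambda|$ gives \eqref{eq:hit}. The smaller variable $Z=|K\cap K'_\ell\cap\Lambda|$, together with Lemma~\ref{lem:glue}, gives \eqref{eq:back}.
\end{proof}

In a sphere of radius $r$ in $T_i$, at most $q_i^a$ vertices lie at distance $2a$ from a given one, for $0\leq a\leq r$. Bounding the norm by the largest row sum, we see from \eqref{eq:apriori} that
\begin{equation}\label{eq:sphere}
\|\tau^S_p\|_\Lambda\leq\prod_i(1+r_i)\quad\text{if $p\leq p_t$ and $\Lambda$ is contained in a product of spheres of radii $r_i$.}
\end{equation}

Let $\be_i$ be the $i$th unit vector. By Fekete's lemma and \eqref{eq:apriori}, there are $\eta_i\in[0,\infty)$ with
\[
e^{-\eta_i}=\lim_{n\to\infty}f_{p_t}(n\be_i)^{1/n}=\sup_{n\geq1}f_{p_t}(n\be_i)^{1/n}.
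\]
The next proof builds connections that travel outwards and then return. This is the backscattering idea of Lalley and Sellke \cite{LalleySellke}, used for percolation in \cite{HP}.

\begin{prop}\label{prop:axis}
We have $f_{p_t}(\bn)\leq2e^{-\eta_in_i}$ for every $i$ and $\bn$. Consequently $\eta_i=0$ for at least one $i$.
\end{prop}

\begin{proof}
Take $p=p_t$. We may assume that $n_i\geq1$. Choose $\ell$ with $\tau_{p,\ell}(\bn)\geq\tau_p(\bn)/2$, so that $\tau_{p,M\ell}(M\bn)\geq(\tau_p(\bn)/2)^M$ for every $M\geq1$ by Harris--FKG. Choose $x,y$ with $\bd(x,y)=2Mn_i\be_i$ and let
\[
\Lambda=\{z:\bd(x,z)=\bd(y,z)=M\bn\}.
\]
The $i$th coordinate of such a $z$ is the midpoint of $x_i$ and $y_i$, and the other coordinates range over spheres. Thus $|\Lambda|\geq e^{M\bdelta\cdot\bn}q_i^{-Mn_i}$. By \eqref{eq:back} and \eqref{eq:sphere},
\[
\tau_p(2Mn_i\be_i)\geq\frac{p\,|\Lambda|\,\tau_{p,M\ell}(M\bn)^2}{16M\ell D(M\bn)},\qquad\text{so that}\qquad f_p(2Mn_i\be_i)\geq\frac{p\,(f_p(\bn)/2)^{2M}}{16M\ell D(M\bn)}.
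\]
Taking $2M$th roots and letting $M\to\infty$ proves the inequality. If every $\eta_i$ were positive, then $f_{p_t}$ would decay exponentially in $|\bn|$, contradicting \eqref{eq:radial} and \eqref{eq:diverges}.
\end{proof}

The next lemma adapts Schonmann's argument for $T\times\Z$ \cite{Schonmann}. The second moment calculation is that of Lyons \cite{Lyons} for quasi-independent percolation on trees.

\begin{lemma}\label{lem:unique}
If $f_p(n\be_i)>1$ for some $i$ and $n$, then $p\geq p_u$.
\end{lemma}

\begin{proof}
We may assume that $p<1$. Write $G=T_i\times H$ and let $o$ be the root of $T_i$. Put $Q=q_i^n$ and choose $\ell$ so that $\pi=\tau_{p,\ell}(n\be_i)$ satisfies $Q\pi^2>1$. The descendants of $o$ (with respect to the fixed end) whose generation is divisible by $n$ form a $Q$-ary tree. Fix $u,v\in H$. Call an edge $ww'$ of the $Q$-ary tree \emph{good} if $(w,u)$ is joined to $(w',u)$, and $(w,v)$ to $(w',v)$, by open paths of length at most $\ell$.

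Let $g_m$ be the probability that a given descending path of $m$ edges is good. Harris--FKG gives $g_{m+1}\geq\pi^2g_m$. Consider two such paths from $o$ sharing exactly $j$ edges, and put $L=2\ell+1$. The last $(m-j-L)_+$ edges of the second path are at distance more than $2\ell$ in $T_i$ from the first path, so their states are independent of it. Both paths are therefore good with probability at most
\[
g_mg_{(m-j-L)_+}\leq g_m^2\pi^{-2(j+L)}.
\]
There are at most $Q^{2m-j}$ such ordered pairs of paths. Hence the number $Z_m$ of good paths of length $m$ from $o$ satisfies
\[
\E Z_m^2\leq(\E Z_m)^2\,\pi^{-2L}\sum_{j\geq0}(Q\pi^2)^{-j}.
\]
It follows that there is an infinite good path from $o$ with probability at least some $\kappa>0$ that does not depend on $u$ and $v$.

On this event, infinitely many $w$ satisfy $(o,u)\leftrightarrow(w,u)$ and $(o,v)\leftrightarrow(w,v)$. If we raise the parameter to any $p'>p$ by sprinkling, then almost surely $(w,u)$ becomes joined to $(w,v)$ within $\{w\}\times H$ for one of these $w$. Thus $\tau_{p'}(x,y)\geq\kappa$ whenever $x_i=y_i$.

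Choose $j\neq i$. We now have $f_{p'}(m\be_j)>1$ for large $m$, so the same argument shows that, for every $p''>p'$, $\tau_{p''}$ is bounded below on pairs with $x_j=y_j$. Harris--FKG gives $\inf\tau_{p''}>0$, and hence $p''\geq p_u$. Let $p'$ and $p''$ decrease to $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pu}]
Choose $i$ with $\eta_i=0$. Let $p_t<p<1$ and write $p=p_t^\theta$ with $0<\theta<1$. Then
\[
\tau_p(n\be_i)\geq\tau_{p_t}(n\be_i)^\theta=q_i^{-\theta n/2+o(n)},
\]
so that $f_p(n\be_i)>1$ for large $n$. Lemma~\ref{lem:unique} gives $p\geq p_u$, and therefore $p_t=p_{2\to2}=p_u$. We have just seen that the inequality $f_p\leq1$ fails for $p>p_u$, and it holds for $p\leq p_u$ by \eqref{eq:apriori}. Finally, $\nabla_p\leq\chi_{p,1/2}^3<\infty$ for $p<p_u$.
\end{proof}

\section{The two-point function at the uniqueness threshold}\label{sec:twopoint}

From now on $G=T^N$, $q=k-1$ and $d=N-1$. By symmetry and Proposition~\ref{prop:axis}, every $\eta_i$ is zero. Write $G=T\times H$ with $H=T^d$. Let $T^+$ be the subtree formed by the root $o$ of $T$ and its descendants, and call $G^+=T^+\times H$ the \textbf{half-space}. For a vertex $w\in T^+$ of generation $n$, define radial matrices on $H$ by
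\[
s_n(u,v)=\tau_p\bigl((o,u),(w,v)\bigr)\qquad\text{and}\qquad t_n(u,v)=\tau_p^{G^+}\bigl((o,u),(w,v)\bigr).
\]
Clearly $t_n\leq s_n$. By \eqref{eq:radial},
\begin{equation}\label{eq:chi}
\chi_{p,1/2}\asymp\sum_{n\geq0}(1+n)q^{n/2}[s_n],
\end{equation}
so that $[s_n]$ and $[t_n]$ are finite for $p<p_u$.

The key observation is that a half-space contains two disjoint copies of itself. Gluing these copies yields inequalities of the form $X\geq cX^2$, and hence bounds that are uniform in $p<p_u$. We use these to show that $s_n$ is an approximate semigroup, and then extract \eqref{eq:main} by Fourier analysis.

\subsection{Half-space estimates}

We first show that connection probabilities decay as we move into the half-space. Any exponent greater than $1/3$ would serve in place of $2/5$.

\begin{lemma}\label{lem:depth}
There is $p_0\in(0,p_u)$ such that $t_{n+j}\leq Cq^{-2j/5}t_n$ entrywise, for all $n,j\geq0$ and $p\in[p_0,p_u]$.
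\end{lemma}

\begin{proof}
Since $\eta_1=0$, there is $n_0\geq1$ with $\tau_{p_u}(n_0\be_1)>q^{-21n_0/40}$. We can therefore choose $\ell_0\geq1$ and $p_0\in(0,p_u)$ with $\tau_{p_0,\ell_0}(n_0\be_1)\geq q^{-21n_0/40}$.

Let $j\geq1$, let $w\in T^+$ have generation $n$, and put $x=(o,u)$ and $y=(w,v)$. Let $\Lambda$ consist of the $q^j$ vertices $(w',v)$ with $w'$ a descendant of $w$ of generation $n+j$. We can join $y$ to $z\in\Lambda$ as follows. Open the first $\min\{j,\ell_0\}$ edges of the geodesic. Then cross successive segments of length $n_0$ by open paths of length at most $\ell_0$, and open the remaining edges, of which there are fewer than $n_0$. All these paths stay in $G^+$. By Harris--FKG and \eqref{eq:apriori},
\[
\tau^{G^+}_{p,\ell_0j}(z,y)\geq p_0^{\ell_0+n_0}q^{-21j/40}\qquad\text{and}\qquad\tau_p^{G^+}(z,y)\leq q^{-j/2}.
\]
Also $\tau_p^{G^+}(x,z)=t_{n+j}(u,v)$ for every $z\in\Lambda$, and $\|\tau_p^{G^+}\|_\Lambda\leq j+1$ by \eqref{eq:sphere}. Inequality \eqref{eq:back} gives
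\[
t_n(u,v)\geq\frac{c}{j(j+1)}\,q^{j}\,q^{-21j/20}\,q^{j/2}\,t_{n+j}(u,v)=\frac{c\,q^{9j/20}}{j(j+1)}\,t_{n+j}(u,v).\qedhere
\]
\end{proof}

Let $w,w'\in T^+$ have generations $n,m$. Take the clusters of $(w,u)$ and $(w',v)$ in two independent percolations on $G^+$, and let $P_{n,m}(u,v)$ be the probability that they share a vertex of $\{o\}\times H$. We claim that
\begin{equation}\label{eq:copies}
s_{n+m}\geq p^2P_{n,m}\qquad\text{and}\qquad t_m\geq p^4P_{0,m}.
\end{equation}
For the first inequality, deleting an edge of $T$ splits $G$ into two half-spaces. If the clusters in these half-spaces contain corresponding boundary vertices, then opening one more edge joins them. Thus $s_{n+m+1}\geq pP_{n,m}$. For the second, use the half-spaces rooted at two distinct children $o',o''$ of $o$. If the cluster of $(o',u)$ in the first contains $(o',z)$ and the cluster in the second contains $(o'',z)$, open the edges from $(o,u)$ to $(o',u)$, from $(o',z)$ to $(o,z)$, and from $(o,z)$ to $(o'',z)$. This gives $t_{m+1}\geq p^3P_{0,m}$. Finally, $s_j\geq ps_{j+1}$ and $t_j\geq pt_{j+1}$ by Harris--FKG.

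\begin{lemma}\label{lem:flat}
For $p\in[p_0,p_u)$ we have $\sum_{\bn\in\N^d}\widetilde t_0(\bn)\leq C$.
\end{lemma}

\begin{proof}
Let $[u,v]\subseteq H$ be the product of the geodesic segments from $u_i$ to $v_i$, and let $\Lambda=\{o\}\times[u,v]$. By \eqref{eq:apriori}, $\|\tau_p^{G^+}\|_\Lambda\leq(\sum_{j\in\Z}q^{-|j|/2})^d$. So \eqref{eq:hit} and \eqref{eq:copies} give $t_0(u,v)\geq c\sum_{z\in[u,v]}t_0(u,z)t_0(z,v)$, that is,
\[
\widetilde t_0(\bn)\geq c\sum_{\ba+\bb=\bn}\widetilde t_0(\ba)\,\widetilde t_0(\bb).
\]
Thus $X=\sum_\bn\widetilde t_0(\bn)$ satisfies $X\geq cX^2$. It is finite because $p<p_u$, and so $X\leq1/c$.
\end{proof}

We next insert the weight $D(\bn)$ into this sum. For this we replace \eqref{eq:gladkov} by the tree-graph inequality of Aizenman and Newman \cite{AN}, a consequence of BK which states that on any graph
\begin{equation}\label{eq:treegraph}
\P(x\leftrightarrow y\leftrightarrow z)\leq\sum_a\P(x\leftrightarrow a)\,\P(a\leftrightarrow y)\,\P(a\leftrightarrow z).
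\end{equation}

\begin{lemma}\label{lem:bubble}
Let $A$ be a radial matrix on $H$ or on $G$ with $0<[A]<\infty$ and $\sum_\bn\widetilde A(\bn)^2\leq C_0$. For each vertex $u$, let $K_u$ be a random set of vertices with
\[
\P(z\in K_u)=A(u,z)\qquad\text{and}\qquad\P(z,z'\in K_u)\leq C_0\sum_aA(u,a)A(a,z)A(a,z').
\]
Let $K'_v$ be a copy of $K_v$ independent of $K_u$. Then, for some $c>0$ depending only on $C_0$ and $G$,
\[
\sum_v\P(K_u\cap K'_v\neq\emptyset)\,\Delta(u,v)^{1/2}\geq c[A]^2.
\]
\end{lemma}

\begin{proof}
Let $W$ be the entrywise square of the matrix $A^2$. Given $\bn$ and $\ba$, at most $D(\bn)$ vectors $\bb$ make $(\ba,\bb,\bn)$ admissible, and the same holds with $\ba$ and $\bb$ exchanged. Using $2xy\leq x^2+y^2$, we get $(\widetilde A\circledast\widetilde A)(\bn)\leq C_0D(\bn)$. Hence, by \eqref{eq:radial},
\[
[W]\leq CC_0^2\sum_\bn e^{-\bdelta\cdot\bn/2}D(\bn)^3\leq C'C_0^2.
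\]
The variable $Z_v=|K_u\cap K'_v|$ has $\E Z_v=A^2(u,v)$ and $\E Z_v^2\leq C_0^2(AWA)(u,v)$. Two applications of Cauchy--Schwarz now give
\[
[A]^4=\Bigl(\sum_v\E Z_v\,\Delta(u,v)^{1/2}\Bigr)^2\leq C_0^2[W][A]^2\sum_v\P(Z_v>0)\Delta(u,v)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:surface}
For $p\in[p_0,p_u)$ we have $[t_0]\leq C$.
\end{lemma}

\begin{proof}
Let $K_u$ be the set of $z\in H$ such that $(o,u)\leftrightarrow(o,z)$ in $G^+$. The tree $T^+$ has $q^j$ vertices of generation $j$. By \eqref{eq:treegraph} in $G^+$ and Lemma~\ref{lem:depth},
\[
\P(z,z'\in K_u)\leq\sum_{j\geq0}q^j\sum_{a\in H}t_j(u,a)t_j(a,z)t_j(a,z')\leq C\sum_{j\geq0}q^{-j/5}\sum_{a\in H}t_0(u,a)t_0(a,z)t_0(a,z').
\]
Lemma~\ref{lem:flat} bounds $\sum_\bn\widetilde t_0(\bn)^2$, so Lemma~\ref{lem:bubble} applies to $A=t_0$, uniformly in $p$. With \eqref{eq:copies} it gives $[t_0]\geq p^4[P_{0,0}]\geq c[t_0]^2$. Since $[t_0]$ is finite, the claim follows.
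\end{proof}

We can now return to the whole graph. Splitting a path at its highest point, as we do below, is a device taken from \cite{Hnonuni,HP}.

\begin{prop}\label{prop:ancona}
At $p=p_u$, for all $n,m\geq0$,
\[
c\,s_ns_m\leq s_{n+m}\leq s_ns_m\quad\text{entrywise,}\qquad\text{and}\qquad q^{n/2}[s_n]\asymp1.
\]
\end{prop}

\begin{proof}
If $w'$ lies on the geodesic from $o$ to $w$, then every path from $\{o\}\times H$ to $\{w\}\times H$ visits $\{w'\}\times H$. So $s_{n+m}\leq s_ns_m$ for every $p$, by BK.

Let $p\in[p_0,p_u)$ and take $\Lambda=\{o\}\times H$. Then $\|\tau_p^{G^+}\|_\Lambda=\|t_0\|_{2\to2}\leq[t_0]\leq C$. Inequalities \eqref{eq:hit} and \eqref{eq:copies} give
\begin{equation}\label{eq:products}
t_nt_m\leq Cs_{n+m}\qquad\text{and}\qquad t_0t_m\leq Ct_m.
\end{equation}
Consider a self-avoiding open path from $(o,u)$ to $(w,v)$, where $w\in T^+$ has generation $n$. Its projection to $T$ has a unique highest vertex, which is the $j$th ancestor $o_j$ of $o$ for some $j\geq0$. The path lies in the half-space rooted at $o_j$ and visits $\{o_j\}\times H$. Splitting it there and using BK, Lemma~\ref{lem:depth} and \eqref{eq:products}, we obtain
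\[
s_n\leq\sum_{j\geq0}t_jt_{n+j}\leq C\sum_{j\geq0}q^{-4j/5}\,t_0t_n\leq C't_n.
\]
Together with \eqref{eq:products}, this proves that $c\,s_ns_m\leq s_{n+m}$.

Put $\alpha_n=q^{n/2}[s_n]$. The sequence $c\alpha_n$ is supermultiplicative, and it is bounded by \eqref{eq:chi} because $p<p_u$. Hence $\alpha_n\leq1/c$. Both this bound and the matrix inequality pass to $p=p_u$ by monotone convergence. At $p_u$ the sequence $\alpha_n$ is also submultiplicative. If $\alpha_n<1$ for some $n\geq1$, then it would decay exponentially, contradicting \eqref{eq:diverges} and \eqref{eq:chi}. Since $\alpha_0\geq1$, we have $\alpha_n\geq1$ for every $n$.
\end{proof}

\subsection{Pointwise estimates}

Write $f=f_{p_u}$ and $F_m(\bn)=f(m,\bn)$ for $m\in\N$ and $\bn\in\N^d$. The \textbf{mass} of a non-negative function $F$ on a set $E\subseteq\N^d$ is $\sum_{\bn\in E}F(\bn)D(\bn)$, and $\mass(F)$ denotes its mass on $\N^d$. By \eqref{eq:radial}, Proposition~\ref{prop:ancona} says that
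\begin{equation}\label{eq:semigroup}
F_{m+m'}\asymp F_m\circledast F_{m'}\qquad\text{and}\qquad\mass(F_m)\asymp1.
\end{equation}
We will combine this with the invariance of $f$ under permutations of its $N$ arguments.

For $\theta\in(0,\pi)^d$ put
\[
U_\bn(\theta)=\prod_{i=1}^d\frac{\sin((n_i+1)\theta_i)}{\sin\theta_i},\qquad\mathrm d\mu=\prod_{i=1}^d\frac2\pi\sin^2\theta_i\,\mathrm d\theta_i,\qquad\widehat F=\sum_\bn F(\bn)U_\bn.
\]
The products of Chebyshev polynomials $U_\bn$ are orthonormal in $L^2(\mu)$ and satisfy $|U_\bn|\leq D(\bn)=U_\bn(0)$. Moreover, $U_\ba U_\bb$ is the sum of the $U_\bn$ for which $(\ba,\bb,\bn)$ is admissible. So, for functions of finite mass, $\circledast$ is associative, $\widehat{F\circledast F'}=\widehat F\widehat{F'}$, mass is multiplicative, and
\begin{equation}\label{eq:inversion}
|\widehat F|\leq\mass(F),\qquad F(\bn)\leq D(\bn)\int|\widehat F|\,\mathrm d\mu.
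\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:twopoint}]
Put $\sigma(\theta)=\max_i\sin\theta_i$. We claim that, for every integer $r\geq1$,
\begin{equation}\label{eq:average}
\frac1r\sum_{m=r}^{2r-1}|\widehat F_m(\theta)|\leq C\min\Bigl\{1,\frac1{r\sigma(\theta)}\Bigr\}.
\end{equation}
The bound by a constant follows from \eqref{eq:semigroup} and \eqref{eq:inversion}. For the other bound, choose $i$ with $\sin\theta_i=\sigma(\theta)$. Then
\[
\sigma(\theta)\sum_{m=r}^{2r-1}|\widehat F_m(\theta)|\leq\sum_{m=r}^{2r-1}\sum_\bn f(m,\bn)\frac{D(\bn)}{1+n_i}.
\]
The terms with $n_i\geq r$ contribute at most $r^{-1}\sum_{m=r}^{2r-1}\mass(F_m)\leq C$. For each $j<r$, exchanging the arguments $m$ and $n_i$ of $f$ and using $1+m>r$ shows that the terms with $n_i=j$ contribute at most $\mass(F_j)/r$. Summing over $j<r$ proves \eqref{eq:average}.

Let $J=3d+1$, let $M\geq2J$, and put $r=\lfloor M/2J\rfloor$. For any $m_1,\ldots,m_J\in\{r,\ldots,2r-1\}$, the remainder $m_0=M-\sum_{j=1}^Jm_j$ is non-negative, and $F_M\leq CF_{m_0}\circledast\cdots\circledast F_{m_J}$ by \eqref{eq:semigroup}. Since $|\widehat F_{m_0}|\leq C$, we get
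\[
F_M(\bn)\leq CD(\bn)\int\prod_{j=1}^J|\widehat F_{m_j}|\,\mathrm d\mu.
\]
Average over $m_1,\ldots,m_J$ and apply \eqref{eq:average}. Since $\mu(\sigma\leq s)\leq Cs^{3d}$ and $J>3d$,
\[
F_M(\bn)\leq CD(\bn)\int\min\{1,(r\sigma)^{-1}\}^J\,\mathrm d\mu\leq C'D(\bn)(1+M)^{-3d}.
\]
The last bound also holds for $M<2J$, as $f\leq1$. Taking $M$ to be the largest of the $N$ arguments of $f$, we conclude that
\begin{equation}\label{eq:upper}
f(\bn)\leq CD(\bn)(1+|\bn|)^{-3d-1}\qquad\text{for every }\bn\in\N^N.
\end{equation}
This is the required bound, since $3d+1=3N-2$.
\end{proof}

For the lower bound we need to pass from mass to pointwise values.

\begin{lemma}\label{lem:double}
Let $1\leq a\leq b$ be integers, and suppose that $F_m$ has mass at least $\kappa$ on $[a,b]^d$. Then $F_M(\bn)\geq c\kappa^2b^{-3d}D(\bn)$ for $M\in\{2m,2m+1\}$ and all $\bn\in\{0,\ldots,2a+1\}^d$.
\end{lemma}

\begin{proof}
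Increasing one argument of $f$ by $1$ multiplies $f$ by at least $p_u$, by Harris--FKG. We may therefore assume that $M=2m$ and that each $n_i$ is even and at most $2a$. In the $i$th coordinate, cut $[a,b]$ into at most $Cb/(1+n_i)$ intervals of at most $n_i+1$ integers, and split each interval by parity. This partitions $[a,b]^d$ into at most $Cb^d/D(\bn)$ cells, and $(\ba,\bb,\bn)$ is admissible whenever $\ba$ and $\bb$ lie in the same cell. The sum of $F_m$ over $[a,b]^d$ is at least $\kappa(1+b)^{-d}$. By \eqref{eq:semigroup} and Cauchy--Schwarz,
\[
F_{2m}(\bn)\geq c\sum_{\text{cells }E}\Bigl(\sum_{\ba\in E}F_m(\ba)\Bigr)^2\geq c'\kappa^2b^{-2d}\,\frac{D(\bn)}{b^d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:twopoint}]
Let $m\geq\lambda\geq N$ be integers. By \eqref{eq:upper}, the mass of $F_m$ on $\{|\bn|>\lambda m\}$ is at most $Cm\sum_{r>\lambda m}r^{-2}\leq C'/\lambda$. For each $i$, its mass on $\{n_i<m/\lambda\}$ is at most
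\[
Cm\Bigl(\frac m\lambda\Bigr)^3\sum_{\bn'\in\N^{d-1}}\frac{D(\bn')^2}{(m+|\bn'|)^{3d+1}}\leq\frac{C'}{\lambda^3}.
\]
Since $\mass(F_m)\geq c$, we can fix $\lambda$, depending only on $G$, so that $F_m$ has mass at least $c/2$ on $[\lceil m/\lambda\rceil,\lambda m]^d$ for all $m\geq\lambda$. Lemma~\ref{lem:double} and symmetry then show that
\begin{equation}\label{eq:lower}
f(\bn)\geq cD(\bn)(1+|\bn|)^{-3d-1}
\end{equation}
for every $\bn\in\N^N$ in which one coordinate is at least $\lambda$ times each of the others. Here and below, finitely many small $\bn$ are covered by the positivity of $f$.

To remove this restriction, let $m\geq d$ and write $m=m_1+\cdots+m_d$ with each $m_i\geq m/(2d)$. Define
\[
E_i=\{\bn\in\N^d:\lambda m\leq n_i\leq2\lambda m,\text{ and }n_j\leq m\text{ for }j\neq i\}.
\]
For $\bn\in E_i$ we may apply \eqref{eq:lower} to $(m_i,\bn)$, which gives $F_{m_i}(\bn)\geq cm^{-3d}D(\bn)$. Since $\sum_{\bn\in E_i}D(\bn)^2\geq cm^{3d}$, the mass of $F_{m_i}$ on $E_i$ is at least a positive constant. By \eqref{eq:semigroup},
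\[
F_m\geq c\,(F_{m_1}\mathbf 1_{E_1})\circledast\cdots\circledast(F_{m_d}\mathbf 1_{E_d}).
\]
The right-hand side also has mass at least a positive constant. By the triangle inequalities in the definition of admissibility, each coordinate of a point in its support lies between $\lambda m-(d-1)m\geq m$ and $2\lambda m+(d-1)m\leq3\lambda m$. Lemma~\ref{lem:double}, with $a=m$ and $b=3\lambda m$, now gives $F_M(\bn)\geq cM^{-3d}D(\bn)$ whenever $M\geq2d$ and $\max_in_i\leq M$. By symmetry, \eqref{eq:lower} holds on all of $\N^N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
By Theorem~\ref{thm:twopoint}, $f(\bn)\leq C(1+|\bn|)^{2-2N}$. Hence
\[
\sum_x\tau_{p_u}(0,x)^2\asymp\sum_\bn f(\bn)^2\leq C\sum_{r\geq1}r^{3-3N}<\infty.
\]
By \eqref{eq:radial},
\[
\nabla_{p_u}\asymp\sum_{(\ba,\bb,\bn)\text{ admissible}}f(\ba)f(\bb)f(\bn)\leq\Bigl(\sum_\bn f(\bn)\Bigr)^3\leq C\Bigl(\sum_{r\geq1}r^{1-N}\Bigr)^3,
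\]
which is finite for $N\geq3$. Now let $N=2$ and $r=2^j$ with $j\geq1$. Every triple of vectors with even coordinates in $[r,2r)$ is admissible. There are $(r/2)^6$ such triples, and each contributes at least $cr^{-6}$ by Theorem~\ref{thm:twopoint}. Summing over $j$ shows that $\nabla_{p_u}=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Write $\chi_p=\chi_{p,1/2}$ and let $0<p<p_u$. The proof of \cite[Lemma 2.2]{H} shows that $\chi_{p+\eps}<\infty$ whenever $\eps<c(1-p)/\chi_p$. By \eqref{eq:diverges}, $\chi_p\geq c'/(p_u-p)$.

For the upper bound, Theorem~\ref{thm:triangle} and \eqref{eq:treegraph} allow us to apply Lemma~\ref{lem:bubble} to $A=\tau_p$ and the clusters of $G$, uniformly in $p<p_u$. With the second inequality of Lemma~\ref{lem:glue}, this gives a constant $c>0$ such that
\[
\chi_{p+\eps}\geq c\,\eps\,\chi_p^2\qquad\text{whenever }0<p<p+\eps<p_u.
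\]
Suppose that $p^*=p+4/(c\chi_p)$ is less than $p_u$. Increase the parameter successively by $2^{1-j}/(c\chi_p)$ for $j=0,1,\ldots$. By induction, the tilted susceptibility after $j$ increases is at least $2^j\chi_p$. All these parameters are below $p^*$, so $\chi_{p^*}=\infty$, contradicting $p^*<p_u=p_t$. Hence $\chi_p\leq4/(c(p_u-p))$.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.} 36:107--143, 1984.
\bibitem{Gladkov} N. Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457, 2024.
\bibitem{GL} S. Gou\"ezel and S. P. Lalley. Random walks on co-compact Fuchsian groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46:129--173, 2013.
\bibitem{Grimmett} G. Grimmett. \emph{Percolation}. Second edition, Springer, 1999.
\bibitem{H} T. Hutchcroft. Statistical physics on a product of trees. arXiv:1712.04911, 2017.
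\bibitem{Hhyp} T. Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29:766--810, 2019.
\bibitem{Hnonuni} T. Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.} 33:1101--1165, 2020.
\bibitem{Htriangle} T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} 189, 2022.
\bibitem{HP} T. Hutchcroft and M. Pan. Dimension jump at the uniqueness threshold for percolation in $\infty+d$ dimensions. arXiv:2412.15895, 2024.
\bibitem{Kozma} G. Kozma. Percolation on a product of two trees. \emph{Ann. Probab.} 39:1864--1895, 2011.
\bibitem{LalleySellke} S. P. Lalley and T. Sellke. Hyperbolic branching Brownian motion. \emph{Probab. Theory Related Fields} 108:171--192, 1997.
\bibitem{Lyons} R. Lyons. The Ising model and percolation on trees and tree-like graphs. \emph{Comm. Math. Phys.} 125:337--353, 1989.
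\bibitem{LS} R. Lyons and O. Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27:1809--1836, 1999.
\bibitem{OpenAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, September 2026.
\bibitem{Peres} Y. Peres. Percolation on nonamenable products at the uniqueness threshold. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36:395--406, 2000.
\bibitem{PW} M. A. Picardello and W. Woess. The full Martin boundary of the bi-tree. \emph{Ann. Probab.} 22:2203--2222, 1994.
\bibitem{Schonmann} R. H. Schonmann. Percolation in $\infty+1$ dimensions at the uniqueness threshold. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.
\bibitem{Trojan} B. Trojan. Heat kernel and Green function estimates on affine buildings. arXiv:1310.2288, 2013.
\bibitem{Yamamoto} K. Yamamoto. Percolation on the product graph of a regular tree and a line does not satisfy the triangle condition at the uniqueness threshold. arXiv:1811.01477, 2018.
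\end{thebibliography}
}

\end{document}
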